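\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{question}[proposition]{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ball}{\mathbb B}
\newcommand{\ii}{\mathbf i}
\newcommand{\LL}{\mathcal L}
\newcommand{\Bx}{\operatorname{Box}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title[Orlik's conjecture away from $2$]
{Orlik's conjecture on integral monodromy, away from the prime $2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Milnor lattice, integral monodromy, weighted homogeneous singularity,
Reidemeister torsion, Newton diagram, Shephard group}

\begin{abstract}
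Orlik conjectured in 1972 that the monodromy of a weighted homogeneous
isolated singularity is conjugate over $\Z$ to its rational canonical form.
We prove this over $\Z[1/2]$ for every such singularity. We prove it over
$\Z$ whenever the order of the monodromy is not divisible by $4$, and more
generally unless three eigenvalue multiplicities of a specified kind
coincide. In all cases it holds over $\Z$ for the sum of two copies of the
Milnor lattice. The results apply to every diagonal symmetry of finite
order, and so to every element of a Shephard group acting on its sign
representation.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a weighted homogeneous polynomial on $V=\C^n$, with positive
integer weights $w_i$, degree $D$, and an isolated critical point at $0$.
Let $g$ be a diagonal linear map of finite order $d$ preserving $f$. Then
$g$ acts on the {\it Milnor lattice}
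$$H=\tilde H_{n-1}(f^{-1}(1),\Z),$$
which we regard as a $\Z[t]$-module with $t$ acting as $g$. The basic example
is the {\it monodromy} $x_i\mapsto e^{2\pi\ii w_i/D}x_i$.
Much is known about $H$:
\begin{enumerate}
\item[$\bullet$] It is free of rank $\prod_i(D/w_i-1)$ over $\Z$ \cite{Milnor,MO}.
\item[$\bullet$] The trace of $g$ is $(-1)^{n-\dim V^g}$ times the Milnor number
of $f|_{V^g}$. So the weights and $g$ determine the multiplicity $\nu(e)$ of
each cyclotomic polynomial $\Phi_e$ in the characteristic polynomial.
\item[$\bullet$] Putting $p_i=\prod_{\nu(e)\ge i}\Phi_e$, one has
$H\otimes\Q\cong\bigoplus_i\Q[t]/(p_i)$.
\end{enumerate}
For a ring $R$, call $H$ {\it standard over $R$} if
$H\otimes R\cong\bigoplus_iR[t]/(p_i)$. Orlik \cite[Conjecture 3.1]{Orlik}
conjectured that $H$ is standard over $\Z$ when $g$ is the monodromy.

The strongest result in the literature is that of Hertling and Mase \cite{HM},
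which builds on work of Orlik and Randell \cite{OR}. They prove the
conjecture for {\it invertible} polynomials, that is, Thom--Sebastiani sums
of chains and cycles, and show that it is preserved by Thom--Sebastiani sums.
Their proofs start from explicit descriptions of $H$ for chains and cycles.
Our main result makes no assumption on the shape of $f$.

\begin{theorem}\label{main}
Let $f$ and $g$ be as above.
\begin{enumerate}
\item[(i)] $H$ is standard over $\Z[1/2]$.
\item[(ii)] $H$ is standard over $\Z$, provided that for each odd $m$ no
positive value occurs three times among $\nu(m),\nu(2m),\nu(4m),\nu(8m),\ldots$.
\item[(iii)] $H\oplus H$ is standard over $\Z$.
\end{enumerate}
\end{theorem}

\begin{corollary}
Orlik's conjecture holds for every weighted homogeneous isolated singularity
whose monodromy has order not divisible by $4$.
\end{corollary}

An example is $x^7+xy^{10}+xz^9+y^5z^6$, with weights $(15,9,10)$ and degree
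$105$. No invertible polynomial has these weights. Theorem~\ref{main} does
not settle the whole conjecture. What it leaves open is the vanishing of
certain ideal classes of order at most two; see Section~\ref{remarks}.

Our starting point was the sign representation of a Shephard group, studied
by Orlik, Reiner and Shepler \cite{ORS}. This representation is defined over
$\Z$ by the order complex $\Delta$ of a regular complex polytope, and $\Delta$
is an equivariant deformation retract of the Milnor fiber of an invariant of
least degree. They identify it over $\C$. Since each group element is
diagonalizable, we obtain integral information.

\begin{corollary}
Every element of a Shephard group acts on the top reduced homology of
$\Delta$ by a matrix conjugate over $\Z[1/2]$ to its rational canonical form.
The same holds over $\Z$ if its order is not divisible by $4$.
\end{corollary}

The difficulty in Theorem~\ref{main} is global. Smith theory describes $H$
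at each prime, but leaves classes in the Picard groups of the orders
$\Z[t]/(\prod_{e\in T}\Phi_e)$. After reviewing these orders in
Section~\ref{review}, we express the classes in Section~\ref{fibers} through
the Reidemeister torsions of the singularities on the fixed subspaces.
Section~\ref{newton} computes these torsions from the Newton diagram, and
Section~\ref{proof} uses them to construct generators.

Several tools are borrowed. We use Milnor's proof of duality for torsion
\cite{MilnorDuality}, with local terms at fixed points as in L\"uck
\cite{Lueck}. Counting lattice points in boxes by local $h$-vectors goes back
to Stanley \cite{Stanley}, and was applied to monodromy by Stapledon
\cite{Stapledon}. Lemma~\ref{covering} is a relative of Brieskorn's criterion
for homology spheres \cite{Brieskorn}.

\section{Notation and review of cyclic lattices}\label{review}

Put $G=\langle g\rangle$. For $e\mid d$, let $\chi_e$ be the character with
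$\chi_e(g)=e^{2\pi\ii/e}$, and let $K_e$ be its field of values. For a set
$T$ of divisors of $d$, put
$$\Lambda_T=\Z[t]\Big/\Big(\prod_{e\in T}\Phi_e\Big)\subset\prod_{e\in T}K_e .$$
For a $\Z G$-lattice $M$, let $M_T$ be its image in
$M\otimes_{\Z G}\prod_{e\in T}K_e$. Define $\nu$ and $p_i$ for $M$ as we did
for $H$. If $M$ is standard over every $\Z_p$ and $\nu=a$ on $T$, then $M_T$
is projective of rank $a$ over $\Lambda_T$.

\begin{lemma}\label{reduction}
Let $R$ be $\Z$ or $\Z[1/2]$, and let $M$ be standard over every $\Z_p$.
Suppose that $R\otimes\bigwedge^aM_T$ is free for each level set
$T=\{e:\nu(e)=a\}$ with $a>0$. Then $M$ is standard over $R$.
\end{lemma}

\begin{proof}
Extend scalars to $R$, and induct on the number of distinct $p_i$. Let
$q=p_a$ be the last one different from $1$, and $T$ the corresponding level
set. Then $M/qM=M_T$, as one sees locally. It is free, because a projective
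module over a ring of dimension one is determined by its rank and determinant
\cite{Serre}.

The lattice $qM$ satisfies the hypotheses, with polynomials $p_i/q$. By
induction it has generators $k_1,\ldots,k_a$, with $k_i$ killed by $p_i/q$. In
particular $k_a=0$. Multiplication by $q$ maps $M/qM$ onto the finite module
$qM/q^2M$, so a basis of $M/qM$ gives a second generating $a$-tuple of
$qM/q^2M$. Over a finite commutative ring, two generating $a$-tuples differ by
an invertible matrix. Since $k_a=0$ we may take its determinant to be $1$. It
is then a product of elementary matrices, and so lifts to $R\otimes\Lambda_T$.

Thus $M/qM$ has a basis $h_1,\ldots,h_a$ with $qh_i\equiv k_i \bmod q^2M$.
Changing $h_i$ by an element of $qM$ gives $qh_i=k_i$. The $h_i$ generate $M$,
and $p_ih_i=0$. Comparing ranks finishes the proof.
\end{proof}

A {\it $p$-segment with top $e_0$} is a set $S$ of divisors of the form
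$e_0/p^j$ that contains $e_0$. The ring $\Lambda_T\otimes\Z_p$ is the product
of the rings $\Lambda_S\otimes\Z_p$ over the maximal $p$-segments $S\subset T$.
Call a vector in $\prod_{e\in S}(K_e\otimes\Q_p)^\times$ {\it negligible} if
it is a unit of $\Lambda_S\otimes\Z_p$ times a vector with entries in
$\Q_p^\times$. Write $x\sim y$ if $x/y$ is negligible. The next lemma is a
form of Swan's theorem that Swan modules of cyclic groups are free \cite{Swan}.

\begin{lemma}\label{swan}
An invertible fractional ideal of $R\otimes\Lambda_T$ is principal if it has a
negligible generator on every maximal $p$-segment, for each $p\notin R^\times$.
\end{lemma}

\begin{proof}
We may assume $R=\Z$. After scaling by a rational vector, the local generators
have entries in $\Z_p^\times$. Extending them by $1$, we may assume
$\Lambda_T=\Z G$. For a subgroup $U=\langle h\rangle$, let $\langle x\rangle$
be the vector equal to $x$ at the characters trivial on $U$, and to $1$
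elsewhere. By multiplicativity, it suffices to treat an ideal with local
generators $\langle x_p\rangle$ for one subgroup $U$.

Choose $k>0$ prime to $d$ with $kx_p\equiv1\bmod|U|\Z_p$ for all $p\mid d$.
For these $p$, both $\langle kx_p\rangle$ and $y=1+h+\cdots+h^{k-1}$ are units
of $\Z_pG$. At the other primes, $y/\langle k\rangle$ is a unit. So
$y/\langle k\rangle$ generates the ideal.
\end{proof}

We record cyclotomic numbers by formal sums $X=\sum_{h\in G}x_h[h]$ with
$x_h\in\Z$. Put
$$\ev_eX=\prod_{\chi_e(h)\ne1}(1-\chi_e(h))^{x_h},\qquad
\dv X(e)=\sum_{\chi_e(h)=1}x_h .$$
By M\"obius inversion, every integer function on the divisors of $d$ has the
form $\dv X$. When a prime $p$ is fixed, {\it below $e_0$} means at all
integers $e_0/p^j$ with $j\ge0$.

\begin{lemma}\label{symbols}
If $\dv X=0$ below $e_0$, then $(\ev_eX)_{e\in S}$ is negligible for every
$p$-segment $S$ with top $e_0$. Moreover $\ev_{e_0}X$ is a unit at $p$.
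\end{lemma}

\begin{proof}
We may divide $G$ by $\ker\chi_{e_0}$. If the order of $h$ is not a power of
$p$, then $1-h$ is a unit in $\Lambda_S\otimes\Z_p$. By hypothesis, the
coefficients of the elements of any given order $p^j$ sum to zero. It remains
to consider $[h^k]-[h]$ with $p\nmid k$ and $h$ of order $p^j$. Its values
agree with those of the unit $1+h+\cdots+h^{k-1}$, up to the factor $k$ at the
characters trivial on $h$.
\end{proof}

For odd $m\mid d$ define, as a product in the group ring,
$$\theta_m=\prod_{q\mid d,\ q\text{ odd prime}}
\Big(\big[g_q^{\,q^{v_q(m)}}\big]-\big[g_q^{\,q^{v_q(m)-1}}\big]\Big).$$
Here $g_q$ generates the Sylow $q$-subgroup of $G$, and the second term is
omitted if $q\nmid m$. Then $\dv\theta_m(e)$ is $1$ if the odd part of $e$ is
$m$, and $0$ otherwise. Also $\theta_m$ vanishes in $\Z[G/\ker\chi_e]$ unless
$m\mid e$.

\section{Milnor fibers and their fixed sets}\label{fibers}

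Let $\ball$ be the unit ball in $V$, and
$F_\pm=\{x\in\partial\ball:\pm\operatorname{Re}f(x)\ge0\}$. These are smooth
manifolds with a common boundary, and $F_+$ is equivariantly homotopy
equivalent to $f^{-1}(1)$. So the homology of $(\ball,F_+)$ is $H$, placed in
degree $n$.

The invariant polynomials with the given weights and an isolated critical
point at $0$ form a Zariski open subset of a space spanned by monomials.
Within it, $F_+$ moves by equivariant isotopy. We may therefore take $f$
generic and with real coefficients. The weighted circle action contains an
element of finite order exchanging $F_+$ and $F_-$. Together with $G$ and
complex conjugation it generates a finite group. Choose a smooth triangulation
of $(\ball;F_+,F_-)$ invariant under this group \cite{Illman}, in which
stabilizers fix simplices pointwise.

Let $C$ be the chain complex of $(\ball,F_+)$, and choose an oriented simplex
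in each $G$-orbit. Let $\epsilon(J)$ be the number of orbits with stabilizer
$J$, counted with the sign $(-1)^{\dim}$. The complex $C\otimes_{\Z G}K_e$ has
a basis given by the orbits with stabilizer in $\ker\chi_e$. Hence
\begin{equation}\label{euler}
(-1)^n\nu(e)=\sum_{J\subset\ker\chi_e}\epsilon(J).
\end{equation}
The basis also defines, up to sign, a generator $\tau_e$ of the determinant
line $\det(H\otimes_{\Z G}K_e)^{(-1)^n}$. If $\nu(e)=0$, this is a number
$\rho(e)\in K_e^\times$, the {\it Reidemeister torsion}. With this convention,
multiplication by $u$ from degree $1$ to degree $0$ has torsion $u^{-1}$.

Let $\psi_i$ be the character by which $G$ scales $x_i$. For a subgroup $J$,
choose $g_{J,i}\in J$ with $\psi_i(g_{J,i})=e^{2\pi\ii/|\psi_i(J)|}$. Define
$$z_e=\sum_{(J,i):\ J\cap\ker\psi_i\subset\ker\chi_e}\epsilon(J)\,[g_{J,i}].$$

For a subgroup $U$, the restriction of $f$ to $V^U$ again has an isolated
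critical point. (If $V^U=0$, its Milnor lattice is $\Z$.) All our
constructions apply to $V^U$ with its $G$-action, and we indicate this by a
subscript $U$.

A {\it tie} is a pair $(e_0,e)$ with $\nu(e_0)=\nu(e)>0$ and $e_0/e>1$ a power
of a prime $p$. Its {\it subgroup} is the smallest $p$-subgroup $U$ not
contained in $\ker\chi_{e_0}$. The subgroups of $\ker\chi_e$ that do not
contain $U$ are exactly the subgroups of $\ker\chi_{e_0}$. Therefore
\begin{equation}\label{tie}
\nu_U(e)=0\qquad\text{and}\qquad z_e-z_{e_0}=z_{U,e}.
\end{equation}
Finally, for $a\ge0$ put
$$\Psi_a(e)=(-1)^n\big(\min(a,\nu(e))-a-na\big).$$

\begin{proposition}\label{local}
Let $p$ be a prime.
\begin{enumerate}
\item[(i)] $H$ is standard over $\Z_p$.
\item[(ii)] For each $e$ there is a formal sum $\lambda_e$ with
$2\dv\lambda_e=\dv z_e+\Psi_{\nu(e)}$ below $e$. If $\nu(e)=0$, then
$\rho(e)\sim\ev_e\lambda_e$.
\item[(iii)] Let $S$ be a $p$-segment with top $e_0$ on which $\nu=a>0$. Put
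$\rho_{e_0}=1$, and $\rho_e=\rho_U(e)$ for the other $e\in S$, where $U$ is
the subgroup of the tie $(e_0,e)$. Then
$(\bigwedge^aH_S)^{(-1)^n}\otimes\Z_p$ is generated by a negligible multiple of
$$\big(\tau_e\,\rho_e^{-1}\ev_e(-\lambda_{e_0})\big)_{e\in S}.$$
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P=\langle s\rangle$ be the Sylow $p$-subgroup, of order $p^v$. Let $P_b$
be its subgroup of order $p^b$, and $n_b=\dim V^{P_b}$. Fix $m\mid d$ prime to
$p$, and pass to the direct factor $O=\Z_p[t]/(\Phi_m)$ of $\Z_p[G/P]$. This
is a product of discrete valuation rings. We argue in one of them, the
numerical data being the same in all. Put $f_b=s^{p^{v-b}}-1$ and
$R_b=O[s]/(f_b)$. The chains fixed by $P_b$ give subcomplexes
$C^0\supset C^1\supset\cdots$. Each $C^b/C^{b+1}$ is a based free
$R_b$-complex, and the homology of $C^b$ is $O$-free and lies in degree $n_b$.

An {\it elementary complex} starts at some level $b$ with $R_b$ in degree
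$n_b$, and is then extended to the levels $b-1,\ldots,0$. At each level $b$,
its homology lies in degree $n_b$ and is cyclic, with a generator $\eta_b$
whose annihilator is $(q_b)$. At the start $\eta_b=1$ and $q_b=f_b$. To pass
from level $b+1$ to level $b$, put $q=q_{b+1}$ and $k=n_b-n_{b+1}$, and add
copies of $R_b$ in degrees $n_{b+1}+1,\ldots,n_b$. The first maps $1$ to
$\eta_{b+1}$. The following differentials are $q,\ f_b/q,\ q,\ldots$, and
$\eta_b$ is the next term of this sequence. So $q_b=q$ for $k$ even, and
$q_b=f_b/q$ for $k$ odd. If $k=0$, nothing is added.

We construct a sum $Y$ of elementary complexes and a filtered map $Y\to C^0$
that is a quasi-isomorphism at each level. Suppose this is done at level
$b+1$, and that $n_b>n_{b+1}$. Extend the complexes to level $b$. The map
extends, because $C^b$ has no homology below degree $n_b$. Its cone is
equivalent to a bounded free $R_b$-complex, so the induced map on homology is
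an isomorphism in the stable category of $R_b$-lattices. The source has no
free summand, since each $q_b$ is a proper divisor of $f_b$. Hence this map is
split injective with free cokernel, and we account for the cokernel by
starting new elementary complexes. The polynomials $q_b$ remain totally
ordered by divisibility. This proves (i).

The induced map to $C^b/C^{b+1}$ is a quasi-isomorphism of based free
complexes. Let $u_b\in R_b^\times$ be its torsion. Consider a character
$\chi=\chi_e$ belonging to $O$, with $P\cap\ker\chi=P_c$. The torsions of
$C^0$ and $Y$ at $\chi$ differ by $\prod_{b\le c}\chi(u_b)$.

We compute the torsion of one elementary complex relative to $\eta_0$. Write
$q_b$ as a product of powers of binomials $h-1$, and let $Q_b$ be the
corresponding formal sum. Put $\pi_b=\dv Q_b$. Thus $\pi_b$ is $1$ at the
characters where $q_b$ vanishes, and $0$ at the others. For $b\le c$, the
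symbol of $f_b$ lies in $\ker\chi$. So modulo symbols in $\ker\chi$, the sum
$Q=(-1)^{n_b}Q_b$ is the same at all levels $b\le c+1$ where the complex is
defined. It is zero if the complex starts at a level $\le c$.

In the step to a level $b\le c$, exactly one of $q$ and $f_b/q$ is nonzero at
$\chi$. Up to a rational factor, the step contributes
$(\ev_eQ)^{\lceil k/2\rceil}$ if $\pi_{b+1}(e)=0$, and
$(\ev_eQ)^{\lfloor k/2\rfloor}$ otherwise. In both cases the exponent is
$(k+\pi_b(e)-\pi_{b+1}(e))/2$. The total torsion is therefore the value of
$\frac12(n-n_{c+1}+\pi_0(e))\,Q$.

Add these formal sums over the summands of $Y$, and adjust the coefficient of
$[1]$ to obtain $\lambda_e$ with $\dv\lambda_e(e)=0$. Put $a=\nu(e)$. Since the
$q_0$ are totally ordered, $\sum\pi_0(e)\pi_0(e')=\min(a,\nu(e'))$. Hence for
$e'$ below $e$,
$$2\dv\lambda_e(e')=(-1)^n\big((n-n_{c+1})(\nu(e')-a)+\min(a,\nu(e'))-a\big).$$
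On the other hand, a subgroup $J\subset\ker\chi_{e'}$ contributes to
$\dv z_e(e')$ through $n$ indices $i$ if $J\subset\ker\chi_e$, and through
$n-n_{c+1}$ indices otherwise. By \eqref{euler},
$$\dv z_e(e')=(-1)^n\big(na+(n-n_{c+1})(\nu(e')-a)\big).$$
This proves (ii).

For (iii), let $U=P_{c_0+1}$. The wedge product of the $\eta_0$ that survive
on $S$ generates $\bigwedge^aH_S\otimes\Z_p$. Apply the computation above both
to $C^0$ and to $C^{c_0+1}$. The dual or the wedge product itself, according
to the sign of $(-1)^n$, then has entries
$$\tau_e\,\rho_e^{-1}\ev_e(\lambda_{U,e}-\lambda_e)\prod_{b\le c_0}\chi_e(u_b)^{-1}$$
up to rational factors, with $\lambda_{U,e_0}=0$. The last product is a unit
of $\Lambda_S\otimes\Z_p$. By \eqref{tie}, the sum
$\lambda_e-\lambda_{U,e}-\lambda_{e_0}$ has divisor zero below $e$. It is a
combination of the $[s^{p^j}]$, so its value under $\ev_e$ is $1$.
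\end{proof}

\begin{proposition}\label{duality}
There are elements $\kappa'_J\in\pm G$ such that, whenever $\nu_U(e)=0$, the
number $\rho=\rho_U(e)$ has the following properties.
\begin{enumerate}
\item[(i)] $\bar\rho/\rho=\prod_{U\subset J\subset\ker\chi_e}\chi_e(\kappa'_J)$.
\item[(ii)] $\rho\bar\rho$ is $\ev_ez_{U,e}$ times a rational number times a
root of unity.
\end{enumerate}
\end{proposition}

\begin{proof}
Complex conjugation inverts $G$ and preserves stabilizers. It permutes the
chosen simplices up to $\pm G$. Let $\kappa'_J$ be the alternating product of
the determinants of these monomial matrices on the simplices with stabilizer
$J$, with the appropriate overall exponent $\pm1$. This gives (i).

For (ii), replace $V$ by $V^U$ and put $\chi=\chi_e$. After adding a collar
along $F_-$, the simplices outside $F_+$ give an equivariant handle
decomposition of $\ball$ relative to $F_+$. Reversing it gives one relative to
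$F_-$. There a $k$-simplex with stabilizer $J$ contributes a handle whose core
is the unit disc of a real representation $W$ of $J$, with
$W\oplus\R^k\cong V$. The triangulation is smooth, so the link of the simplex
is the sphere of an invariant fan in $W$. We may therefore compute torsion
with linear cell structures.

If $J\subset\ker\chi$, the twisted homology of the core relative to its
boundary has rank one and lies in degree $2n-k$. Its fundamental class differs
from the cell basis by a rational factor.

Otherwise the core is acyclic. Its compactification is the smash product of a
trivial sphere with the spheres of the nontrivial $\psi_i|_J$. The sphere of
$\psi_i$ has, besides two fixed points, one orbit of $1$-cells and one of
$2$-cells, with boundary map $g_{J,i}-1$. Smashing with it leaves the torsion
unchanged if $J\cap\ker\psi_i\not\subset\ker\chi$, since the two orbits give
acyclic complexes with inverse torsions. Otherwise it multiplies the torsion
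by $(\chi(g_{J,i})-1)^{(-1)^k}$. Thus the acyclic cores together contribute
$\ev_ez_e$.

The homology groups of the cores form the adjoint of $C\otimes K_e$, up to
rational rescaling of the basis. This complex has torsion $\bar\rho^{-1}$. So
the torsion of $(\ball,F_-)$ is $\bar\rho^{-1}\ev_ez_e$, up to rational
numbers and roots of unity. But a symmetry of the triangulation commuting with
$G$ carries $(\ball,F_-)$ to $(\ball,F_+)$.
\end{proof}

\section{Torsion and the Newton diagram}\label{newton}

Add to $f$ generic multiples of the powers $x_i^L$, where $L$ is a large
multiple of $d$. This changes none of the Milnor numbers on the fixed
subspaces. Triangulate the resulting Newton diagram using only its vertices.
We obtain a simplicial fan subdividing $\R_{\ge0}^n$, whose generators are
exponents of invariant monomials.

Identify a cone $\sigma$ with its set of generators. Let $I(\sigma)$ be the
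set of coordinates that occur in them, and $G_\sigma$ the subgroup fixing
these coordinates. Call $\sigma$ {\it full} if $|\sigma|=|I(\sigma)|$. The
empty cone is full.

Let $\Bx(\sigma)$ be the set of lattice points $b=\sum_{v\in\sigma}\beta_vv$
with $0\le\beta_v<1$. It is a group under addition modulo $\Z\sigma$. Put
$y_v(b)=e^{2\pi\ii\beta_v}$, and let $\dim b$ be the number of nonzero
$\beta_v$. Let $\chi^b$ be the character of the monomial $x^b$. Write
$\Bx_\chi(\sigma)$ for the set of $b$ with $\chi^b=\chi$, and
$r(\sigma)=|\Bx_1(\sigma)|$.

Fix $\chi=\chi_e$. A full cone is {\it good} if $G_\sigma\subset\ker\chi$.
For a full cone, $\Bx(\sigma)=\Z^{I(\sigma)}/\Z\sigma$ maps onto the
characters trivial on $G_\sigma$. So $\Bx_\chi(\sigma)$ has $r(\sigma)$
elements if $\sigma$ is good, and is empty otherwise.

Kouchnirenko's formula \cite{Kouchnirenko} says that the Milnor number on
$V^U$ is $(-1)^{\dim V^U}\sum(-1)^{|\sigma|}|\Bx(\sigma)|$, summed over the
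full cones with $U\subset G_\sigma$. M\"obius inversion over subgroups gives
\begin{equation}\label{kouch}
\epsilon(J)=\sum_{\sigma\text{ full},\ G_\sigma=J}(-1)^{|\sigma|}r(\sigma).
\end{equation}

Let $\sigma$ be full and $v\in\sigma$. Let $o=o_{\sigma,v}$ be the order of
the character $y_v$ of $\Bx_1(\sigma)$, and $c=c_{\sigma,v}=r(\sigma)/o$. Then
$y_v(b)^o=\chi^b(g_{\sigma,v})$ for an element $g_{\sigma,v}\in G$, unique
modulo $G_\sigma$. If $\sigma$ is good, then
\begin{equation}\label{norm}
\prod_{b\in\Bx_\chi(\sigma)}(X-y_v(b))=(X^o-\chi(g_{\sigma,v}))^c .
\end{equation}

These data depend only on the {\it wall} $\sigma-v$. Indeed
$c=r(\sigma-v)$, and $o\beta_v$ is the linear form that vanishes on the wall,
is positive on $v$, and maps the invariant exponents in $\Z^{I(\sigma)}$ onto
$\Z$. A wall {\it interior} to the orthant of $I(\sigma)$ lies in two full
cones with the same coordinates, and they give inverse elements
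$g_{\sigma,v}$. Any other wall is a full cone $\sigma'$ with
$I(\sigma)=I(\sigma')\cup\{i\}$, and then $g_{\sigma,v}=g_{G_{\sigma'},i}$.
Each pair $(\sigma',i)$ with $i\notin I(\sigma')$ arises exactly once.

Choose once and for all a side of each interior wall, and define
$$
\begin{aligned}
\delta_e&=\sum_{\text{interior walls of good cones}}(-1)^{|\sigma|}\,
c_{\sigma,v}[g_{\sigma,v}],\\
N_e&=\sum_{\sigma\text{ good}}(-1)^{|\sigma|}
\Big(\sum_{v\in\sigma}c_{\sigma,v}[g_{\sigma,v}]-|\sigma|\,r(\sigma)[1]\Big).
\end{aligned}
$$
By \eqref{kouch} and the description of the walls,
\begin{equation}\label{walls}
2\delta_e=z_e+N_e\quad\text{in }\Z[G/\ker\chi_e],
\text{ modulo the relations }[h]=[h^{-1}].
\end{equation}
For a tie $(e_0,e)$ with subgroup $U$, we have
$\delta_e-\delta_{e_0}=\delta_{U,e}$ and $N_e-N_{e_0}=N_{U,e}$. By
\eqref{norm}, for $j\mid e$,
\begin{equation}\label{divN}
\dv N_e(e/j)=-\sum_{\sigma\text{ good}}(-1)^{|\sigma|}
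\sum_{b\in\Bx_{\chi^j}(\sigma)}\dim b .
\end{equation}

Our aim is to show that $N_e$ nearly disappears when $\nu(e)=0$. Counting
generators shows that the full faces of a full cone $\sigma$ are closed under
union and intersection. Let $\sigma_1,\ldots,\sigma_k$ be the maximal proper
ones. Their complements $\sigma-\sigma_i$ are disjoint, and we call them the
{\it blocks} of $\sigma$. The coordinates in $I(\sigma)-I(\sigma_i)$ occur
only in the $i$th block. Hence
$$\Bx(\sigma)\longrightarrow\prod_iB_i,\qquad B_i=\Bx(\sigma)/\Bx(\sigma_i),$$
is surjective. Write $b_i\in B_i$ for the {\it components} of $b$.

For a function $F$ on full cones, put
$F^\flat(\sigma)=\sum_{A}(-1)^{|A|}F(\bigcap_{i\in A}\sigma_i)$, where $A$ runs
over the subsets of $\{1,\ldots,k\}$. By M\"obius inversion and the crosscut
theorem,
\begin{equation}\label{flat}
\sum_{\sigma\text{ full}}(-1)^{n-|\sigma|}F(\sigma)
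=\sum_{\sigma\text{ full}}\ell(\sigma)F^\flat(\sigma),\qquad
\ell(\sigma)=\sum_{\sigma'\supset\sigma\text{ full}}(-1)^{n-|\sigma'|}.
\end{equation}
The cones containing $\sigma$ project to a simplicial subdivision of the
orthant in the remaining coordinates, and $\ell(\sigma)$ is the sum of its
local $h$-vector. So $\ell(\sigma)\ge0$, by Stanley's theorem that the local
$h$-vector of a geometric subdivision of a simplex is nonnegative
\cite[Theorem 4.6]{Stanley}.

Take $F=|\Bx_\chi|$. The left side of \eqref{flat} is then $\nu(e)$, and
$F^\flat(\sigma)$ counts the points of $\Bx_\chi(\sigma)$ with all components
nonzero. We conclude that {\it if $\nu(e)=0$ and $\ell(\sigma)\ne0$, then
every point of $\Bx_\chi(\sigma)$ has a zero component.} The next lemma
describes how this can happen. Let $\Omega(\sigma)$ be the group of points of
$\Bx(\sigma)$ whose character is a power of $\chi$.

\begin{lemma}\label{covering}
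Let $\sigma$ be good, and suppose that every point of $\Bx_\chi(\sigma)$ has a
zero component. Let $Z'$ be the Sylow $2$-subgroup of $G_{\sigma_0}$, where
$\sigma_0=\bigcap_i\sigma_i$. Then one of the following holds.
\begin{enumerate}
\item[(A)] Some component vanishes on all of $\Omega(\sigma)$.
\item[(B)] There is a set $A$ of at least two blocks, and elements
$\zeta_i\in B_i$ of order two for $i\in A$, with these properties. Each
$b\in\Omega(\sigma)$ has $b_i\in\{0,\zeta_i\}$ for $i\in A$; call
$\{i\in A:b_i\ne0\}$ its {\em pattern}. The patterns in $\Bx_{\chi^j}(\sigma)$
have size $\equiv j(|A|-1)\bmod2$. For $i\ne i'$ in $A$, some
$b^{ii'}\in\Bx_1(\sigma)$ has components $\zeta_i,\zeta_{i'}$ and all others
zero. A point of $\Omega(\sigma)$ has empty pattern exactly when it involves
only coordinates fixed by $Z'$. Finally, $\chi(Z')$ has order $2$ if $|A|$ is
even, and is trivial if $|A|$ is odd.
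\end{enumerate}
\end{lemma}

\begin{proof}
Restriction of characters gives a homomorphism $\varphi$ from $\prod B_i$ onto
the cyclic group dual to $G_{\sigma_0}/G_\sigma$. The image of
$\Bx_\chi(\sigma)$ in $\prod B_i$ is a fiber of $\varphi$. This fiber is the
product of its $p$-primary parts. For each $p$, the images under $\varphi$ of
the $p$-parts of the $B_i$ are nested.

Let $p$ be odd, and take a point $x$ of the $p$-part of the fiber with as many
nonzero components as possible. Suppose $x_i=0$, although the $i$th component
does not vanish on this whole $p$-part. By nesting, $\ker\varphi$ contains an
element $y$ of $p$-power order with $y_i\ne0$ and at most one other nonzero
component. One of $x\pm y$ then has more nonzero components than $x$, a
contradiction. Let $E$ be the set of components that vanish on the odd part of
the fiber. It follows that each point of the $2$-part has a zero component in
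$E$.

Assume that (A) fails, and let $B_i'$ be the $2$-part of $B_i$. Take a point
$x$ of the $2$-part of the fiber with as many nonzero components in $E$ as
possible, and take $i\in E$ with $x_i=0$. By maximality, $\varphi$ is
injective on $B_i'$. Also by maximality,
\begin{equation}\label{exchange}
\text{if $0\ne y\in B_i'$, $y'\in B'_{i'}$, $i'\ne i$ and $\varphi(y+y')=0$,
then $i'\in E$ and $y'=-x_{i'}$.}
\end{equation}
Let $A=\{i':\varphi(B'_{i'})\ne0\}$. Since (A) fails, $A$ contains $i$ and at
least one more block. Apply \eqref{exchange} with $y$ of order two. It shows
that each $i'\in A-i$ lies in $E$, that $\varphi$ is injective on $B'_{i'}$,
and that $x_{i'}$ is the element $\zeta_{i'}$ of order two.

Adding $\zeta_i+\zeta_{i'}$ to $x$ lets any $i'\in A$ play the role of $i$.
So \eqref{exchange} also shows that at most one $B'_{i'}$ with $i'\in A$ has
an element of order four. The $2$-part of the fiber lies over
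$(|A|-1)\varphi(\zeta_i)$. This gives the statements on components, on
parities and on $\chi(Z')$, and $b^{ii'}$ is a lift of $\zeta_i+\zeta_{i'}$.
Finally, $Z'$ fixes all coordinates outside the blocks of $A$, and a point
with $b_i=\zeta_i$ involves a coordinate moved by $Z'$ because
$\varphi(\zeta_i)\ne0$.
\end{proof}

\begin{proposition}\label{cancel}
Suppose that $\nu(e)=0$.
\begin{enumerate}
\item[(i)] $\dv N_e(e/j)=0$ for every odd $j\mid e$.
\item[(ii)] $\ev_eN_e$ is rational.
\item[(iii)] If $e$ is even, the $2$-adic valuation of $\ev_eN_e$ is even.
\end{enumerate}
\end{proposition}

\begin{proof}
We use \eqref{flat} for functions that vanish on cones that are not good. So
we need only compute $F^\flat(\sigma)$ for $\sigma$ as in
Lemma~\ref{covering}. In case (A), removing the block in question changes
neither goodness nor $\Omega$. Each function $F$ below depends only on these,
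so $F^\flat(\sigma)=0$.

In case (B), fix the set of blocks outside $A$ that are removed. For
$A'\subset A$, let $\sigma(A')$ be the face that keeps, among the blocks in
$A$, exactly those in $A'$. If $\sigma(A)$ is not good, all terms vanish.
Otherwise the points $b^{ii'}$ show that every pattern of parity $|A|-1$
occurs in $\Bx_\chi(\sigma(A))$. So $\sigma(A')$ is good, except when
$A'=\emptyset$ and $|A|$ is even. It suffices to compute the alternating sum
over $A'$.

Let $b$ be a point with $\chi^b=\chi^j$, with $j$ odd, and let $F$ be the
indicator function of the good cones whose box contains $b$. If
$b\in\Bx(\sigma(A))$, its pattern $x$ has parity $|A|-1$, so $x\ne A$. Then
$F(\sigma(A'))=1$ exactly when $x\subset A'$, and the alternating sum is zero.
Hence
\begin{equation}\label{pointwise}
\sum_{\sigma\text{ good},\ b\in\Bx(\sigma)}(-1)^{|\sigma|}=0 .
\end{equation}
With \eqref{divN}, this proves (i).

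Now put $X=1$ in \eqref{norm}, after dividing out the factors $X-1$, and take
the alternating product over good $\sigma$ and $v\in\sigma$. The left sides
cancel by \eqref{pointwise}. Thus
$$\ev_eN_e=\prod_{\sigma\text{ good}}\ \prod_{v:\ \chi(g_{\sigma,v})=1}
o_{\sigma,v}^{\,-(-1)^{|\sigma|}c_{\sigma,v}},$$
which proves (ii).

For (iii), all congruences are modulo $2$. If $\chi(g_{\sigma,v})=1$, then
$c$ is the number of $b\in\Bx_\chi(\sigma)$ with $y_v(b)=1$; otherwise there
are none. Also $c\,v_2(o)\equiv c\,v_2(r)$ and $r\,v_2(r)\equiv0$. So the
valuation is congruent to $\sum_{\sigma\text{ good}}F_1(\sigma)$, where
$$F_1(\sigma)=v_2(r(\sigma))\sum_{b\in\Bx_\chi(\sigma)}\dim b .$$

Call a pair $(\sigma,v)$ with $\sigma$ good {\it marked} if $c_{\sigma,v}$ is
odd and $\chi(g_{\sigma,v})=-1$. Equivalently, $r(\sigma-v)$ is odd and the
characters of $\Omega(\sigma-v)$ are exactly the powers of $\chi^2$. Let $Z$
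be the $2$-subgroup of $G$ with $\chi(Z)=\{\pm1\}$. Call a marked pair {\it
fixed} if the points of $\Omega(\sigma-v)$ involve only coordinates fixed by
$Z$.

The number of marked pairs is congruent to $\dv N_e(e/2)-\dv N_e(e)$. This is
even, by \eqref{walls} and Proposition~\ref{local}(ii) with $p=2$. The marked
pairs that are not fixed are also even in number. Indeed, an interior wall
gives two pairs of the same kind, while a marked wall $\sigma'$ that is not
interior has $\chi(G_{\sigma'})=\{\pm1\}$ and so is fixed. Let $F_2(\sigma)$
be the number of fixed pairs $(\sigma,v)$. We have shown that $\sum F_2$ is
even. It remains to prove $F_1^\flat\equiv F_2^\flat$ in case (B).

Put $\Gamma=\Bx_1(\sigma(\emptyset))$ and $r_0=|\Gamma|$. The points of
$\Bx_\chi(\sigma(A))$ with a given pattern $x$ form a coset $\Gamma_x$ of
$\Gamma$. Fix $v\in\sigma(A)$. Let $o'$ be the order of $y_v$ on $\Gamma$, and
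put $c'=r_0/o'$ and $Y=y_v^{o'}$. A coset of $\Gamma$ contains $c'$ points
with $y_v=1$ if $Y=1$ on it, and none otherwise. As $2b^{ii'}\in\Gamma$, there
are signs $s_i$ and a root of unity $Y_0$ with
$$Y(b^{ii'})=s_is_{i'},\qquad Y(\Gamma_x)=Y_0\prod_{i\in x}s_i .$$

We have $r(\sigma(A'))=2^{\max(|A'|-1,0)}r_0$. Summing over $A'\supset x$
shows that the alternating sum of $F_1$ is congruent to
$\sum_{x\in\mathcal X}\sum_{b\in\Gamma_x}\dim b$. Here $\mathcal X$ consists
of the sets $A-i$, together with $\emptyset$ when $|A|$ is odd. Since
$|\mathcal X|$ is even, $v$ contributes
$c'\cdot\#\{x\in\mathcal X:Y(\Gamma_x)=1\}$. We compare this with the number
of fixed pairs $(\sigma(A'),v)$.

Suppose $|A|$ is even. The contribution of $v$ is odd exactly when $c'$ is
odd, $Y_0=\pm1$, and an odd number of the $s_i$ equal $-1$. Here $Z=Z'$, so a
marked pair is fixed when its wall carries only the empty pattern. The group
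$\Omega(\sigma(\emptyset))/\Gamma$ is generated by $2\Gamma_x$. So
$(\sigma(A'),v)$ is a fixed pair exactly when $c'$ is odd, $Y_0^2=1$, and $Y$
is injective on the group $(\Z/2)^{A'}$ of patterns. The last condition says
that $A'=\{i\}$ and $Y_0s_i=-1$. The two parities agree.

Suppose $|A|$ is odd. We may normalize $\prod s_i=1$. If $Y_0=1$, then
$Y(\Gamma_x)=1$ for $x=\emptyset$ and for an odd number of the sets $A-i$. If
$Y_0=-1$, this holds for an even number of the $A-i$ only. So the contribution
of $v$ is even. Here $Z\supset Z'$, so the wall of a fixed pair carries only
the empty pattern, and being marked forces $Y_0=-1$. If $i\ne i'$ lie in $A'$,
then $Y=1$ on one of $b^{ii'}+\Gamma$ and $b^{ii'}+\Gamma_\emptyset$, so the
pair is not fixed. The $|A|+1$ cones with $|A'|\le1$ all have the same group
$\Omega$. So the number of fixed pairs is even as well.
\end{proof}

We can now compute the torsion.

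\begin{theorem}\label{torsion}
There are elements $\kappa_J\in\pm G$ with the following property. If
$\nu_U(e)=0$, then
$$\rho_U(e)\in\Q^\times\cdot\omega\cdot\ev_e\delta_{U,e},$$
where $\omega\in K_e$ is a root of unity with
$\omega^{-2}=\prod_{U\subset J\subset\ker\chi_e}\chi_e(\kappa_J)$.
\end{theorem}

\begin{proof}
Drop the subscripts, and put $u=\rho/\ev\delta$. Conjugation multiplies
$1-\chi(h)$ by $-\chi(h)^{-1}$. The symbols of $\delta$ with $\chi(h)=1$ have
total coefficient $\dv\delta(e)$, which is $0$ by \eqref{walls} and
Propositions~\ref{local}(ii) and \ref{cancel}(i). So we may apply this rule to
all symbols of $\delta$. Group them according to $J=G_\sigma$, and use
Proposition~\ref{duality}(i). This gives $\bar u/u=\prod\chi(\kappa_J)$, with
$\kappa_J$ independent of $U$ and $e$.

By Propositions~\ref{duality}(ii) and \ref{cancel}(ii) and by \eqref{walls},
$u\bar u$ is a rational number times a root of unity. Hence so is $u^2$. It
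remains to show that $u$ has integral valuation above each prime $p$, where
$v_p(p)=1$.

This is clear if $p\nmid e$, since $K_e$ is then unramified at $p$. If
$p\mid e$, Proposition~\ref{local}(ii) and Lemma~\ref{symbols} give
$2v_p(\rho)\equiv v_p(\ev z)\bmod2\Z$. By \eqref{walls} it follows that
$2v_p(u)\equiv-v_p(\ev N)\bmod 2\Z$. The right side is zero for odd $p$, by
Proposition~\ref{cancel}(i) and Lemma~\ref{symbols}. It is even for $p=2$, by
Proposition~\ref{cancel}(iii).
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

Let $R=\Z[1/2]$ for part (i), and $R=\Z$ otherwise. Two distinct cyclotomic
polynomials are comaximal in $R[t]$ unless the ratio of their indices is a
power of a prime that is not invertible in $R$. So by Lemma~\ref{reduction}
and Proposition~\ref{local}(i), we may fix a connected component $T$ of the
graph on $\{e:\nu(e)=a\}$ formed by the ties at such primes. Put
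$\LL=(\bigwedge^aH_T)^{(-1)^n}$. We must show that $R\otimes\LL$ is free in
parts (i) and (ii), and that $\LL^2$ is free in part (iii). By
Lemma~\ref{swan}, it suffices to find a global vector that is a local
generator up to negligible factors.

Put $\kappa_e=\prod_{J\subset\ker\chi_e}\kappa_J$. Let $S\subset T$ be a
maximal $p$-segment with top $e_0$. By Proposition~\ref{local}(iii) and
Theorem~\ref{torsion}, $\LL$ is generated on $S$, up to a negligible factor, by
\begin{equation}\label{generator}
\big(\tau_e\ev_e(-\delta_e)\cdot\omega_e^{-1}\cdot\ev_eD_S\big)_{e\in S},
\qquad D_S=\delta_{e_0}-\lambda_{e_0}.
\end{equation}
Here $\omega_e\in K_e$ satisfies $\omega_e^{-2}=\chi_e(\kappa_e/\kappa_{e_0})$.
By \eqref{walls} and Proposition~\ref{local}(ii),
\begin{equation}\label{divD}
2\dv D_S=\dv N_{e_0}-\Psi_a\quad\text{below }e_0 .
\end{equation}

\medskip
\noindent{\it Proof of (iii).}
Choose $\Theta$ with $\dv\Theta=\Psi_a$, and put
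$$\gamma_e=\tau_e^2\,\ev_e(N_e-2\delta_e-\Theta)\,\chi_e(\kappa_e).$$
By Proposition~\ref{cancel}(ii), $\ev_e(N_e-N_{e_0})$ is rational for
$e\in S$. So up to rational factors, $\gamma$ divided by the square of
\eqref{generator} has entries
$\ev_e(N_{e_0}-\Theta-2D_S)\,\chi_e(\kappa_{e_0})$. This vector is negligible
by \eqref{divD} and Lemma~\ref{symbols}.\qed

\medskip
\noindent{\it Proof of (i) and (ii).}
We first remove the roots of unity. Let $g_2$ generate the Sylow $2$-subgroup
of $G$. Write $\kappa_e=(-1)^{\alpha_e}g_2^{\beta_e}h_e^2$, with $h_e$ of odd
order. For $e,e'\in T$ put
$$\phi_e(e')=\begin{cases}\chi_e(h_{e'})&\text{if }4\nmid e,\\
\ii^{\alpha_{e'}}\chi_e(g_2)^{\lfloor\beta_{e'}/2\rfloor}\chi_e(h_{e'})
&\text{if }4\mid e.\end{cases}$$
Then $\omega_e^{-1}=\pm\phi_e(e)/\phi_e(e_0)$ for $e\in S$. If $4\nmid e$,
this is because every root of unity in $K_e$ has odd order up to sign. If
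$4\mid e$, then $-1$ is a square in $K_e$ and $\chi_e(g_2)$ is not. So
$\beta_e\equiv\beta_{e_0}\bmod2$, and the formula follows.

Consider the vector $\phi_S=(\phi_e(e_0))_{e\in S}$. Up to signs it is the
value of an element of $G$, and so is negligible, unless $p=2$ and $S$ has two
elements divisible by $4$. In part (ii), a $2$-segment has at most two
elements by hypothesis, so the exceptional case is $S=\{e_0,e\}$ with
$4\mid e$. There $\phi_S\sim(\ii,\ii)^{\alpha_{e_0}}\sim(1,\ii)^{\alpha_{e_0}}$,
since some element of $G$ has values $(\ii,\pm1)$. Choose
$y,y'\in\langle g_2\rangle$ with $\chi_e(y)=\ii$ and $\chi_{e_0}(y')=-1$. The
formal sum $[y]+[yy']-[y^2]$ has values $(1,-\ii)$.

In all cases, then, \eqref{generator} is equivalent to
\begin{equation}\label{generator2}
\big(\tau_e\ev_e(-\delta_e)\,\phi_e(e)\cdot\ev_eD'_S\big)_{e\in S}
\end{equation}
for a formal sum $D'_S$, with $D_S'=D_S$ if $p$ is odd. The first three factors
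do not depend on $S$. It remains to find formal sums $E_e$ for $e\in T$ with
$(\ev_eE_e)_{e\in S}\sim(\ev_eD'_S)_{e\in S}$ for all $S$.

In part (i), put $\Theta=0$. In part (ii), choose $\Theta$ with
$\dv\Theta=\dv D'_S$ below the top of each maximal $2$-segment $S$. This is
possible because different $2$-segments have different odd parts. For
$e=2^cm\in T$ with $m$ odd, and for $m'\mid m$, put
$$x_e(m')=\Big\lfloor\frac{\dv N_e(2^cm')-\Psi_a(2^cm')}2\Big\rfloor
-\dv\Theta(2^cm').$$
Let $\theta'_{m'}$ be obtained from $\theta_{m'}$ by replacing each symbol
$[h]$ by $2[h]-[h^2]$. As $h$ has odd order, this does not change the divisor.
Define
$$X_e=\sum_{m'\mid m}x_e(m')\,\theta'_{m'},\qquad E_e=\Theta+X_e .$$

Let $S$ be a $p$-segment with $p$ odd, and let $e\in S$ have odd part $m$. By
Proposition~\ref{cancel}(i), applied to $V^U$ for the subgroup $U$ of the tie
$(e_0,e)$, we have $x_e(m')=x_{e_0}(m')$ for all $m'\mid m$. The remaining
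terms of $X_{e_0}$ vanish in $\Z[G/\ker\chi_e]$. Hence
$\ev_eE_e=\ev_eE_{e_0}$. By \eqref{divD}, no rounding occurs below $e_0$, and
$\dv E_{e_0}=\dv D_S$ there. Lemma~\ref{symbols} gives the required
equivalence. This proves (i).

Finally let $S$ be a $2$-segment. By Lemma~\ref{symbols},
$(\ev_e\Theta)\sim(\ev_eD'_S)$. Each $\ev_eX_e$ is a product of powers of
numbers
$$\frac{(1-\zeta)^2}{1-\zeta^2}=1-\frac{2\zeta}{1+\zeta},$$
where $\zeta\ne1$ is a root of unity of odd order. It is therefore congruent
to $1$ modulo $2$. Since $|S|\le2$, and $\Phi_{2^{c_0}}(t)\equiv2$ modulo
$\Phi_{2^c}(t)$ for $c<c_0$, the ring $\Lambda_S\otimes\Z_2$ contains every
vector of $2$-integral entries congruent to $1$ modulo $2$. So
$(\ev_eX_e)_{e\in S}$ is negligible. This proves (ii).\qed

\section{Remarks and questions}\label{remarks}

\subsection{The remaining case}
The proof treats each component $T$ separately. It shows that
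$\bigwedge^aH_T$ always has order at most two in the Picard group of
$\Lambda_T$, and that it is trivial unless $T$ contains three orders with the
same odd part. The hypothesis of Theorem~\ref{main}(ii) was used only at the
prime $2$ in Section~\ref{proof}. On a $2$-segment with three elements, the
order $\Lambda_S$ imposes congruences finer than those modulo $2$, and our
numbers $\ev_eX_e$ need not satisfy them.

\begin{question}
Is $\bigwedge^aH_T$ trivial also when $T$ contains three orders with the same
odd part?
\end{question}

For the monodromy, this is equivalent to Orlik's conjecture. We have neither
a proof nor a counterexample. By \cite[Theorem 1.3]{HM}, the conjecture does
hold for every Thom--Sebastiani sum of invertible polynomials and polynomials
covered by Theorem~\ref{main}(ii).

\subsection{Noncyclic groups}
Theorem~\ref{main} concerns one symmetry at a time, whereas the sign
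representation of \cite{ORS} is a lattice for a whole Shephard group.

\begin{question}
Let a finite linear group preserve a homogeneous polynomial with an isolated
critical point. Is there an algebraic construction of the Milnor lattice, as a
representation over $\Z$, from the degree and the linear action alone?
\end{question}

\end{document}
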